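\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[parfill]{parskip}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\X}{\mathbb X}
\newcommand{\Y}{\mathbb Y}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Dim}{Dim}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title[Branching multiplicities of simple modules]
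{Branching multiplicities of simple modules over orthogonal Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all multiplicities with which a simple $\so_n$-module can occur as a
submodule of a simple $\so_{n+1}$-module, with no finiteness assumption on either
module. The non-zero values are exactly the numbers $2^d$ with $(2d+1)^2\le n$.
In particular, the multiplicity one property behind the Gelfand-Zeitlin construction
extends to all simple modules if and only if $n\le 8$. Every non-zero multiplicity is
shown to be the degree of an irreducible projective representation of a finite group of
Harish-Chandra bimodules. To prove sharpness, we construct simple modules which
realize the required cocycles.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

Gelfand-Zeitlin theory grew out of the fact that a simple finite dimensional module over
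$\mathfrak{gl}_{n+1}$ or $\so_{n+1}$ restricts without multiplicities to $\mathfrak{gl}_n$ or
$\so_n$, see \cite{GZ}. Its modern aim is to study infinite dimensional simple modules by
restricting along the same chains. This led to the Harish-Chandra subalgebras of \cite{DFO},
to constructions of Harish-Chandra modules over subalgebras of skew-group rings in \cite{MV},
and to the classification of simple Gelfand-Zeitlin modules over $\mathfrak{gl}_n$ in
\cite{KTWWY,We}. For the orthogonal case, see \cite{Ma}.

Here we ask what becomes of the original fact when the modules are arbitrary. Let $V$ be a
simple $\so_{n+1}$-module and $W$ a simple $\so_n$-module. If $W$ embeds into $V$, then the
center of $U(\so_n)$ acts on $V$ locally finitely, so $V$ is a Harish-Chandra module for one step
of the chain. When $W$ is finite dimensional, $\Hom_{\so_n}(W,V)$ is zero or a simple module over
the centralizer of $\so_n$ in $U(\so_{n+1})$, cf.~\cite{Jo}. This centralizer is commutative, so
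the multiplicity is at most one. The argument needs complete reducibility, which is lost for
infinite dimensional $W$. For representations of orthogonal groups over local fields, multiplicity
one for quotients was proved in \cite{AGRS,SZ}; see \cite{Ko} for recent developments. Uniform
bounds, which are not sharp, for $(\g,K)$-modules and for category $\mathcal O$ are obtained
in \cite{Ki}. These results do not cover general simple modules, for which the answer turns
out to be as follows.

\begin{theorem}\label{main}
Let $n\ge3$. As $V$ runs through all simple $\so_{n+1}$-modules and $W$ through all
simple $\so_n$-modules, the set of values of $\dim\Hom_{\so_n}(W,V)$ is
$$
\{0\}\cup\{\,2^d \mid d\ge0,\ (2d+1)^2\le n\,\}.
$$
\end{theorem}

So multiplicity one holds for $n\le 8$, multiplicity $2$ first appears for $n=9$, and
multiplicity $4$ first appears for $n=25$. Theorem~\ref{upper} refines the upper bound in
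terms of the nilpotent orbit of $\Ann W$.

The proof does not need any classification of simple modules. By results of Losev \cite{Lo}, the
Harish-Chandra bimodules attached to $\Ann W$ give an elementary abelian $2$-group $F$;
compare \cite{BFO}. We show that the branching problem is governed by Clifford theory for $F$,
together with data that depend on $W$ only through its annihilator. These data can be computed
using highest weight modules, where the anti-involution argument of Gelfand and Kazhdan \cite{GK}
applies. The idea of replacing a simple module by a highest weight module with the same
annihilator is familiar from the rough structure theory of \cite{MS}. What such a replacement
forgets is a subgroup of $F$ with a $2$-cocycle, and this cocycle is the only source of
higher multiplicities. We do not decide whether higher multiplicities occur for modules that
are Gelfand-Zeitlin for the whole chain.

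Section~\ref{s2} fixes notation and introduces $F$. In Section~\ref{s3} we derive a
multiplicity formula. Section~\ref{s4} treats highest weight submodules, and the upper
bound is deduced in Section~\ref{s5}. Section~\ref{s6} contains a construction of simple
modules, which is used in Section~\ref{s7} to show that all values in Theorem~\ref{main} occur.

\section{Preliminaries}\label{s2}

\subsection{Setup}\label{s2.1}

The ground field is $\C$. We put $\g=\so_{n+1}$, $\h=\so_n$, $H=SO_n$, $U=U(\h)$ and
$r=\lfloor n/2\rfloor$. Then $\g=\h\oplus\mathfrak p$ with $\mathfrak p\simeq\C^n$.
Fix the standard triangular decomposition $\h=\mathfrak n^-\oplus\mathfrak t\oplus\mathfrak n$
and the standard identification $\mathfrak t^*=\C^r$. The Verma module $M(\lambda)$ and its simple
quotient $L(\lambda)$ have highest weight $\lambda-\rho$. For a $U$-module $N$, we write $N_\mu$
for the generalized eigenspace of the center $Z(\h)$ corresponding to $L(\mu)$. The letters
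$E,E',\dots$ denote finite dimensional $H$-modules. We freely use Schur's lemma for modules of
countable dimension. We also use the equality
\begin{equation}\label{centralizer}
U(\g)^H=Z(\g)Z(\h),
\end{equation}
see \cite{Kn}.

\subsection{Harish-Chandra bimodules and small modules}\label{s2.2}

Apart from localizations, all our $U$-bimodules have an adjoint action of $\h$ which integrates
to a rational action of $H$. The finitely generated ones are the {\em Harish-Chandra bimodules}.
For $U$-modules $M$ and $N$, let $\cL(M,N)$ be the largest subbimodule of $\Hom_\C(M,N)$ with a
rational action of $H$. We have
$$
\Hom(Y,\cL(M,N))=\Hom_U(Y\otimes_UM,N),\qquad \cL(M,E\otimes N)=E\otimes\cL(M,N).
$$
We refer to \cite{Ja2} for the standard facts in this subsection. Let $\Dim$ denote
Gelfand-Kirillov dimension. A Harish-Chandra bimodule $Y$ is finitely generated on each side, and
$\Dim Y=\Dim U/J$ if $J$ is its left or its right annihilator. It has finite length if $Z(\h)$
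acts on one side by scalars.

Fix a primitive ideal $I\subset U$ and put $R=U/I$ and $\delta=\Dim R$. Let $K=\Frac R$ be the
Goldie ring of fractions and $\fa$ the smallest non-zero ideal of $R$. A $U$-module is called
{\em small} if each of its finitely generated submodules is killed by an ideal $J$ with
$\Dim U/J<\delta$. Small modules are closed under subquotients, extensions, sums and tensoring
with $E$. An $R$-module is small if and only if it is killed by $\fa$. For a $(U,R)$-bimodule $Y$,
put $Y_K=Y\otimes_RK$. Then
$$
Y\text{ is small}\iff Y\fa=0\iff Y_K=0.
$$

Call a prime algebra $D$ {\em admissible} if it is equipped with a homomorphism $U\to D$ which
sends $Z(\h)$ to scalars and makes $D$ a Harish-Chandra bimodule of dimension $\delta$.
A Harish-Chandra $(U,D)$-bimodule is small exactly when it is torsion over $D$. If $D'$ is also
admissible and $Y$ is a Harish-Chandra $(D',D)$-bimodule, then
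\begin{equation}\label{twosides}
\Frac D'\otimes_{D'}Y\simeq Y\otimes_D\Frac D.
\end{equation}

\begin{lemma}\label{flat}
Let $D$ be admissible and $Y$ a Harish-Chandra $(U,D)$-bimodule.
\begin{enumerate}[$($a$)$]
\item There is a bimodule map $Y\to E\otimes D$ with small kernel.
\item The module $\Tor_1^D(Y,N)$ is small for every $D$-module $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bimodule $Y$ has a resolution by bimodules $E_i\otimes D$. Hence $\Ext^i_D(Y,Y')$, computed
for right modules, is a Harish-Chandra bimodule whenever $Y'$ is one. Choose a finite dimensional
$H$-stable subspace $E^*$ generating $\Hom_D(Y,D)$ over $D$. Evaluation gives a map
$Y\to E\otimes D$. Its kernel is the torsion submodule, since finitely generated torsion-free modules
over a prime noetherian ring embed into free modules. This proves (a).

We claim that $\Ext^1_D(Y,Y')$ is always small. We may assume that $Y'$ is simple and not small.
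Let $D'$ be the image of $U$ acting on $Y'$ on the left. By \eqref{twosides},
$\Frac D'\otimes_{D'}Y'$ is an injective $D$-module. So $\Ext^1_D(Y,Y')$ is torsion over $D'$,
and the claim follows. Apply it to the kernel $Y'$ of $E_0\otimes D\to Y$. We obtain an ideal $J$
with $\Dim U/J<\delta$ such that left multiplication on $Y$ by any element of $J$ factors through
the free module $E_0\otimes D$. Thus $J$ kills $\Tor^D_1(Y,N)$.
\end{proof}

\subsection{The group attached to a primitive ideal}\label{s2.3}

The associated variety of $I$ is the closure of the orbit of a nilpotent element $e$. Include $e$
into a subalgebra $\mathfrak s\simeq\mathfrak{sl}_2$ (or take $\mathfrak s=0$ if $e=0$) and let $Q$
be the centralizer of $\mathfrak s$ in $H$. Let $k(I)$ be the number of distinct odd parts in the
Jordan type of $e$. For each of these parts, choose one non-degenerate irreducible
$\mathfrak s$-submodule of $\C^n$ of that dimension. Let $A\subset Q$ consist of the elements which
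act by $-1$ on an even number of the chosen submodules and trivially on the orthogonal complement
of their sum. Then $Q=Q^\circ A$ and $|A|=2^{\max(k(I)-1,0)}$, see \cite[Chapter~6]{CM}.

By \cite[Theorem~1.3.1]{Lo}, there is an exact monoidal functor $Y\mapsto Y_\dagger$ which
identifies the category of Harish-Chandra $R$-bimodules, modulo the small ones, with a full
subcategory of the category of finite dimensional $Q$-equivariant $R_\dagger$-bimodules. This
subcategory is closed under subquotients. Here $R_\dagger$ is a finite dimensional quotient of the
finite W-algebra of $e$. (In \cite{Lo} the group is simply connected; for our bimodules the action
factors through $Q$.) The Lie algebra of $Q$ acts by commutators with elements of $R_\dagger$.
Therefore all of this remains true with $A$ in place of $Q$.

\begin{proposition}\label{group}
The simple Harish-Chandra $R$-bimodules which are not small can be labelled $X_f$, $f\in F$,
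where $F$ is an elementary abelian $2$-group with $|F|\le|A|$, in such a way that
$K_f:=(X_f)_K$ satisfy
$$
K_1=K,\qquad K_f\otimes_KK_{f'}\simeq K_{ff'}.
$$
For every Harish-Chandra $R$-bimodule $Y$, the bimodule $Y_K$ is a direct sum of copies of the $K_f$.
\end{proposition}

\begin{proof}
Since $R$ is simple modulo small bimodules, $R_\dagger$ has no non-trivial $A$-stable ideals. So
$R_\dagger$ is semisimple and $A$ permutes its simple factors transitively. Equivariant bimodules
are modules over the semisimple algebra $(R_\dagger\otimes R_\dagger^{op})\rtimes A$.

For $a\in A$ and a character $\chi$ of $A$, let $B_{a,\chi}$ be $R_\dagger$ with the right action
twisted by $a$ and the action of $A$ multiplied by $\chi$. This is a simple equivariant bimodule,
and $(a,\chi)\mapsto B_{a,\chi}$ is multiplicative. By transitivity, every simple non-equivariant
bimodule occurs in some $B_{a,1}$. Forgetting the action of $A$ on $B_{a,1}$ and inducing back gives
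$\bigoplus_\chi B_{a,\chi}$. Hence every simple equivariant bimodule is some $B_{a,\chi}$. They form
an elementary abelian $2$-group. Its order is $|A|$, as all of them have dimension $\dim R_\dagger$.
Those in the image of Losev's functor form the required subgroup $F$.
\end{proof}

Note that $X_f$ is the unique simple $R$-subbimodule of $K_f$. So $X_1=\fa$, the $K_f$ are pairwise
non-isomorphic, and their endomorphisms are scalars.

\section{Bimodules attached to pairs of simple modules}\label{s3}

Throughout this section, $W$ is a simple $U$-module with annihilator $I$. For any $N$, the
bimodule $\cL(W,N)$ embeds into $\cL(W,N)_K$, because $\fa W=W$.

\subsection{Action of $F$ on simple modules}\label{s3.1}

Denote by $fW$ the quotient of $X_f\otimes_RW$ by its largest small submodule.

\begin{lemma}\label{action}
The module $fW$ is simple with annihilator $I$, and $f(fW)\simeq W$.
\end{lemma}

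\begin{proof}
Put $X=X_f$ and fix an isomorphism $(\ ,\ ):K_f\otimes_KK_f\to K$. The subbimodule $(X,X)$ of $K$
contains $\fa$ with a small quotient. As $X=X\fa$, it equals $\fa$. Since $\End K_f=\C$, there is
a non-zero scalar $c$ such that $(x,x')x''=c\,x(x',x'')$.

Let $N=X\otimes_RW$ and define $X\otimes_RN\to W$ by $x\cdot(x'\otimes w)=(x,x')w$. For a submodule
$N'\subset N$ we get $\fa N'=X\otimes(X\cdot N')$, which is $0$ or $N$. Moreover,
$X\cdot N=\fa W=W$. Hence $N$ is not small, while all its proper submodules are small. The map
$X\otimes_RN\to W$ induces the last isomorphism.
\end{proof}

If $W'$ is also simple with annihilator $I$, then $\Hom(X_f,\cL(W,W'))=\Hom_U(fW,W')$. Put
$$
D=\cL(W,W),\qquad S=S(W)=\{f\in F\mid fW\simeq W\}.
$$
It follows that the socle of $D$ is $\bigoplus_{f\in S}X_f$ and, by Proposition~\ref{group}, that it
contains $D\fa$. So $D$ embeds into $\Hom_R(\fa,\bigoplus_{f\in S}X_f)$ and is finitely generated.
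Being primitive, $D$ is admissible. By \eqref{twosides}, we have
$$
\Frac D=D_K=\bigoplus_{f\in S}K_f.
$$
For $f,f'\in S$, the product $X_fX_{f'}$ in $D$ is non-zero, as $X_fX_{f'}W=W$. Thus $S$ is a
subgroup and $K_fK_{f'}=K_{ff'}$. In other words, $D_K$ is strongly graded by $S$.

\subsection{Submodules of tensor products}\label{s3.2}

The module $E\otimes W$ has no non-zero small submodule $N$, since $E^*\otimes N$ would map
onto $W$. The next lemma is close to the statement that $E\otimes W$ has essential socle,
which was proved in type $A$ in \cite{CCM} and for holonomic modules in \cite{MMM}.

\begin{lemma}\label{socle}
If $N$ is a non-zero submodule of $E\otimes W$, then $\cL(W,N)\ne0$.
\end{lemma}

\begin{proof}
{\it Step 1.} We reduce to the case $IN=0$. Passing to a submodule, we may assume that $I'=\Ann N$
is prime. Put $R'=U/I'$, so that $\Dim R'\le\delta$. The surjection $E^*\otimes N\to W$ provides a
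non-zero Harish-Chandra $(R,R')$-bimodule $Y\subset\cL(N,W)$. Its left annihilator is $I$, so $Y$
is not small and $R'$ is admissible. Lemma~\ref{flat}(a) gives a non-zero map $Y\to E'\otimes R'$.
As $N$ is faithful over $R'$, the induced map $Y\otimes_{R'}N\to E'\otimes N$ is non-zero. Its image
is a submodule of $E'\otimes E\otimes W$ killed by $I$. Since
$\cL(W,E'\otimes N)=E'\otimes\cL(W,N)$, we may replace $N$ by this image.

{\it Step 2.} A composition series of $E\otimes R$ induces a finite filtration of $E\otimes W$.
After shrinking $N$, we can embed it into a quotient of $Y\otimes_RW$, where $Y$ is a simple
bimodule. As $N$ is not small, $\Ann N=I$. The left annihilator of $Y$ is a prime ideal contained
in $I$, and $\Dim Y\le\delta$. So it equals $I$, and $Y=X_f$ for some $f$. Since $N$ has no
non-zero small submodules, Lemma~\ref{action} gives $N\simeq fW$. Hence $X_f\subset\cL(W,N)$.
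\end{proof}

\begin{lemma}\label{generate}
Let $N$ be a module without non-zero small submodules. Let $Y\subset Y'\subset\cL(W,N)$ be
Harish-Chandra $(U,D)$-bimodules such that $YW=Y'W$. Then $Y'/Y$ is small.
\end{lemma}

\begin{proof}
We first show that the kernel $N_0$ of $Y'\otimes_DW\to N$ is small. Applying Lemma~\ref{flat}(a)
twice, we get a complex
$$
Y'\xrightarrow{\ i\ }E_0\otimes D\xrightarrow{\ q\ }E_1\otimes D
$$
in which $i$ is injective and $\ker q/i(Y')$ is small. By Lemma~\ref{flat}(b), the induced map
$i_W:Y'\otimes_DW\to E_0\otimes W$ has small kernel. If $N_0$ is not small, then Lemma~\ref{socle}
gives a non-zero $y\in\cL(W,i_W(N_0))\subset E_0\otimes D$. We have $q(y)=0$, so
$0\ne y\fa\subset i(Y')$. We may therefore assume that $y=i(y')$ with $y'\ne0$. Then
$y'\otimes W\subset N_0+\ker i_W$. Both summands map to zero in $N$, so $y'W=0$, a contradiction.

The equality $YW=Y'W$ now shows that $(Y'/Y)\otimes_DW$ is a quotient of $N_0$ and hence is small.
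If $Y'/Y$ were not small, it would have a non-zero map to some $E\otimes D$. This would give a
non-zero small submodule of $E\otimes W$.
\end{proof}

\subsection{A multiplicity formula}\label{s3.3}

For a $(U(\g),K)$-bimodule $\X$, write $\X f=\X\otimes_KK_f$, and let $\X^\h$ be the space of
invariants of the adjoint action.

\begin{proposition}\label{clifford}
Let $V$ be a simple $\g$-module containing $W$ and put $\mathbb M=\cL(W,V)_K$.
\begin{enumerate}[$($a$)$]
\item We have $\mathbb M^\h=\Hom_\h(W,V)$.
\item The $(U(\g),K)$-bimodule $\mathbb M$ is semisimple. If $\X$ is a simple summand and
$S'=\{f\in S\mid\X f\simeq\X\}$, then
$$
\mathbb M\simeq\bigoplus_{f\in S/S'}(\X f)^{\oplus m},
$$
where $m$ is the degree of an irreducible projective representation of $S'$.
\end{enumerate}
\end{proposition}

\begin{proof}
The largest small $\h$-submodule of $V$ is $\g$-stable and does not contain $W$, so it is zero.
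Let $Y\subset\mathbb M$ be a Harish-Chandra subbimodule and $Y_0=Y\cap\cL(W,V)$. Then $Y/Y_0$ is
small, so $Y_0\otimes_RW\to Y\otimes_RW$ is surjective with small kernel. Hence the inclusion
$Y_0\subset\cL(W,V)$ extends to $Y$. As a map to $\mathbb M$, the extension agrees with the inclusion
of $Y$, because $Y\fa\subset Y_0$. Thus every Harish-Chandra subbimodule of $\mathbb M$ lies in
$\cL(W,V)$. This implies (a).

We claim that $\mathbb M$ is a simple $(U(\g),D_K)$-bimodule. Let $\mathbb M'$ be a non-zero
subbimodule and $\Y=\mathbb M'\cap\cL(W,V)$. Then $\Y W=V$. For a Harish-Chandra $(U,D)$-bimodule
$Y_1\subset\cL(W,V)$, the $U$-module $Y_1W$ is finitely generated. So it lies in $YW$ for some
Harish-Chandra $(U,D)$-bimodule $Y\subset\Y$. Lemma~\ref{generate}, applied to $Y\subset Y+Y_1$,
gives $Y_1\subset\mathbb M'$. The claim follows.

The algebra $U(\g)\otimes D_K^{op}$ is strongly graded by $S$, with identity component
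$U(\g)\otimes K^{op}$. By Clifford theory \cite{Da}, $\mathbb M$ has a decomposition as in (b), and
$\Hom(\X,\mathbb M)$ is a simple module over a crossed product of $\End\X$ and $S'$. It remains
to see that $\End\X=\C$. An endomorphism is determined by the image of one non-zero element of
$\X\cap\cL(W,V)$. By the first paragraph this image lies in $\cL(W,V)$, which has countable
dimension. So $\End\X$ is a division algebra of countable dimension and equals $\C$.
\end{proof}

\section{Highest weight submodules}\label{s4}

\subsection{Singular vectors}\label{s4.1}

Let $x_{\pm1},\dots,x_{\pm r}$, together with $x_0$ for odd $n$, be the standard weight basis of
$\mathfrak p$. Compose matrix transposition with the automorphism of $\g$ equal to $1$ on $\h$ and
to $-1$ on $\mathfrak p$. The result is an anti-involution $\tau$ of $U(\g)$ which is the identity
on $\mathfrak t$, swaps $\mathfrak n$ and $\mathfrak n^-$, and sends $x_i$ to $x_{-i}$.
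Claim (b) below can also be deduced from \cite{BB}.

\begin{proposition}\label{singular}
Let $V$ be a simple $\g$-module with $\Hom_\h(M(\lambda),V)\ne0$.
\begin{enumerate}[$($a$)$]
\item There is a non-degenerate symmetric bilinear form on $V$ such that
$\langle uv,v'\rangle=\langle v,\tau(u)v'\rangle$ for all $u\in U(\g)$.
\item We have $\dim\Hom_\h(M(\lambda),V)=1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $c$ be a functional on $U(\g)$ which vanishes on $\mathfrak n^-U(\g)+U(\g)\mathfrak n$ and
satisfies $c(xu)=c(ux)=\nu(x)c(u)$ for some weight $\nu$ and all $x\in\mathfrak t$. By the PBW theorem,
$c$ is determined by its values on the symmetrization of $S(\mathfrak p)^{\mathfrak t}$. The latter
algebra is generated by the products $x_ix_{-i}$ and, for odd $n$, by $x_0$. So $\tau$ acts trivially
on it, and $c\circ\tau=c$.

Over $\h$, the module $V$ is a union of modules from category $\mathcal O$. Choose a maximal weight
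$\nu$ of $V_\lambda$ and a non-zero vector $v\in V_\lambda$ of this weight. Choose a functional $l$
with $l(v)=1$ which vanishes on the other $V_\mu$ and on the other weight spaces. The above applies to
$c(u)=l(uv)$. Therefore $\langle uv,u'v\rangle=c(\tau(u)u')$ is well defined and symmetric. It is
non-degenerate, as $V$ is simple.

Let $v_1,v_2\in V^{\mathfrak n}$ have the same weight. Applying the first paragraph to
$c(u)=\langle v_1,uv_2\rangle$, we get $\langle v_1,uv_2\rangle=\langle v_2,uv_1\rangle$ for all $u$.
By the density theorem, $v_1$ and $v_2$ are proportional.
\end{proof}

\subsection{Two singular vectors for even $n$}\label{s4.2}

Call $\lambda$ {\em mixed} if $n$ is even and $\lambda$ has a coordinate in $\Z$ and a coordinate in
$\frac12+\Z$. In this case, let $\sigma$ be the element of the Weyl group which changes the sign of the
last coordinate of each of these two kinds. It depends only on $\lambda+\Z^r$. Every positive root
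which $\sigma$ makes negative is non-integral for $\lambda$.

For $\lambda'\in\lambda+\Z^r$, consider bilinear forms on $M(\lambda')\times M(\lambda)$, with the
bimodule structure $(a\beta b)(v',v)=\beta(\tau(a)v',bv)$. The $H$-finite forms constitute a principal
series bimodule $P(\lambda',\lambda)$. Transposition of forms maps it to $P(\lambda,\lambda')$, and
$(a\beta b)^t=\tau(b)\beta^t\tau(a)$. Evaluation at the highest weight vectors identifies
$P(\lambda',\lambda)$ with the $H$-module induced from the character $\lambda'-\lambda$ of the maximal
torus. In this realization, transposition depends only on $\lambda'-\lambda$.

Put $p_0=x_r+x_{-r}$ and let $H'\simeq SO_{n-1}$ be its stabilizer, with Lie algebra $\h'$.
The map $\tau$ fixes $p_0$ and a Cartan subalgebra of $\h'$ pointwise. Hence it is trivial on $Z(\h')$.

\begin{lemma}\label{intertwiner}
If $\lambda$ is mixed, then there is a bimodule isomorphism
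$\iota:P(\lambda,\sigma\lambda)\to P(\sigma\lambda,\lambda)$ such that $\iota(\beta^t)=\beta$ for all
$\beta\in P(\sigma\lambda,\lambda)^{H'}$.
\end{lemma}

\begin{proof}
Let $\lambda$ vary slightly, keeping fixed the two coordinates changed by $\sigma$. Let $\iota$ be the
normalized intertwining operator for $\sigma$. The roots inverted by $\sigma$ remain non-integral.
Therefore $\iota$ is bijective and, on each isotypic component, holomorphic in $\lambda$, see
\cite[Chapter~III]{Du}. It is enough to show that $\theta(\beta)=\iota(\beta^t)$ is a scalar operator
on $P(\sigma\lambda,\lambda)^{H'}$. By continuity, we may assume that $\lambda$ has no integral roots.

Then $M=M(\lambda)$ and $M'=M(\sigma\lambda)$ are simple, and $P(\sigma\lambda,\lambda)=\cL(M,M')$.
Both $\cL(M,M)$ and $\cL(M',M')$ coincide with the domain $U_0=U/\Ann M$, see \cite{Ja2}. For non-zero
$\beta\in\cL(M,M')$ and $\beta'\in\cL(M',M)$, we have $\beta'\beta\ne0$. Indeed, we can choose $\gamma$
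and $\gamma'$ such that $\gamma'\beta'$ and $\beta\gamma$ are non-zero elements of $\cL(M',M')$, and
then their product is non-zero.

Hence, for a non-zero $H'$-invariant $\beta_0$, the map $\beta\mapsto\beta_0^t\beta$ identifies
$\cL(M,M')^{H'}$ with an ideal of $U_0^{H'}$. By \eqref{centralizer} for $\h'\subset\h$, the domain
$U_0^{H'}$ is a quotient of $Z(\h')$. The operator $\theta$ is $Z(\h')$-linear, so it is multiplication
by an element of the field of fractions of this domain. It is also locally finite, since it
permutes the finite dimensional $H$-isotypic components by an involution. Thus $\theta$ has an
eigenvector and is a scalar.
\end{proof}

\begin{proposition}\label{twovectors}
Let $\lambda$ be mixed and $V$ a simple $\g$-module. Let $\phi:M(\lambda)\to V$ and
$\phi':M(\sigma\lambda)\to V$ be non-zero $\h$-homomorphisms. Then, for $u\in U(\g)$, we have
$u\phi=0$ if and only if $u\phi'=0$.
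\end{proposition}

\begin{proof}
Define bimodule maps $c:U(\g)\to P(\sigma\lambda,\lambda)$ and $c':U(\g)\to P(\lambda,\sigma\lambda)$ by
$$
c(u)(v',v)=\langle\phi'v',u\phi v\rangle,\qquad c'(u)(v,v')=\langle\phi v,u\phi'v'\rangle.
$$
Then $c'(u)=c(\tau(u))^t$. By Lemma~\ref{intertwiner}, $\iota c'$ and $c$ agree on all powers of $p_0$.
These powers generate $U(\g)$ as a $U$-bimodule, since the $H$-orbit of $\C p_0$ is dense in
$\mathfrak p$. So $\ker c=\ker c'$. As $V$ is simple, $u\phi=0$ is equivalent to
$U(\g)u\subset\ker c$, and similarly for $\phi'$.
\end{proof}

\subsection{Left cells}\label{s4.3}

We recall Lusztig's description of left cell representations in types $B$ and $D$, see
\cite[Chapters~4, 5 and~12]{Lu1}, \cite[Chapter~22]{Lu2} and \cite{Ge}. A family is given by the
multiset $T$ of entries of its symbols. Let $T_1$ be the set of entries which occur once, with an extra
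point $\infty$ added in type $B$. If $T_1$ is empty, then $T$ gives two families with one element each,
and they are swapped by the diagram automorphism. Otherwise, the members of the family correspond to
the unordered partitions of $T_1$ into two parts of equal size. For a non-crossing perfect matching
$\mathsf m$ of $T_1$, let $[\mathsf m]$ be the sum of the members which separate every pair of
$\mathsf m$. The $[\mathsf m]$ are exactly the left cell representations in the family. If $[\Gamma]$
denotes the representation of a left cell $\Gamma$, then
$|\Gamma\cap\Gamma'^{-1}|=\dim\Hom([\Gamma],[\Gamma'])$.

We need two operations on cells.
\begin{enumerate}[$($i$)$]
\item Multiplication by the longest element tensors $[\Gamma]$ with the sign. It replaces $T$ by the
complement of $\max T-T$ in $\{0,0,1,1,\dots,\max T,\max T\}$.
\item Let $\Gamma''$ be a left cell in type $D_{a-b}$ with $T_1\ne\varnothing$, and let $w_0$ be the
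longest element of $S_b$. The left cell in type $D_a$ which contains $\{w_0\}\times\Gamma''$ affords
the truncated induced representation. Its multiset is obtained by adding $1$ to the $b$ largest
entries. If this splits a double entry $i$, then the pair $\{i,i+1\}$ is added to the matching;
otherwise the matching is kept.
\end{enumerate}

\begin{lemma}\label{cells}
Let $\Gamma$ be a left cell in a product of Weyl groups of types $A$, $B$ and $D$. There is a right
cell $\Omega$ with $|\Gamma\cap\Omega|=1$. Let $\sigma$ act on the factors of type $D$ as conjugation
by the last sign change, and trivially on the other factors. If $\sigma$ preserves the two-sided cell
of $\Gamma$, then $\Omega$ can be chosen $\sigma$-stable.
\end{lemma}

\begin{proof}
We may consider a single factor. In type $A$, or if $T_1$ is empty, take $\Omega=\Gamma^{-1}$; in the
latter case $\sigma$ does not preserve the two-sided cell. Now let $[\Gamma]=[\mathsf m]$.

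There is a non-crossing matching $\mathsf m'$ such that $\mathsf m\cup\mathsf m'$ is a single cycle.
To see this, place $T_1$ on a circle. If $|T_1|>2$, choose consecutive points $p,q,s$ with
$\{p,q\}\in\mathsf m$. Delete $p$ and $q$ and use induction. Then replace the pair $\{s,s'\}$ of the
resulting matching by $\{q,s\}$ and $\{p,s'\}$. Exactly one partition separates all pairs of
$\mathsf m$ and $\mathsf m'$, and the first claim follows.

It remains to show that, in type $D_a$, every $[\mathsf m']$ is afforded by a $\sigma$-stable left cell.
Both (i) and (ii) preserve stability; note that $a-b\ge1$ in (ii). We use induction on $a$ and normalize
$T$ so that $0$ is not a double entry. If some $i<\max T$ is missing from $T$, lower all entries greater
than $i$ by one and apply (ii). If $T$ has a double entry, then (i) leads to the previous case. Otherwise
$T=\{0,1,\dots,2p-1\}$. For $p=1$ the group is trivial. For $p>1$, choose a pair
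$\{i,i+1\}\in\mathsf m'$, lower all entries greater than $i$ by one and apply (ii).
\end{proof}

\begin{proposition}\label{fixed}
For every $f\in F$ there is $\lambda$ with $\Ann L(\lambda)=I$ such that either
$fL(\lambda)\simeq L(\lambda)$, or $\lambda$ is mixed and $fL(\lambda)\simeq L(\sigma\lambda)$.
\end{proposition}

\begin{proof}
Let $\mu$ be a dominant weight with the central character of $I$, and let $\mathbf W'$ be its integral
Weyl group. In the notation $L(x\mu)$, we take $x\in\mathbf W'$ longest in its coset modulo the
stabilizer of $\mu$. We use the following facts, see \cite{Ja2}.
\begin{itemize}
\item The elements $x$ with $\Ann L(x\mu)=I$ form a left cell $\Gamma$.
\item If $\mu'\in\mu+\Z^r$ is dominant and $L(y\mu')$ is a subquotient of $E\otimes L(x\mu)$ of the same
Gelfand-Kirillov dimension, then $x$ and $y$ lie in one right cell.
\item Reflection in a non-integral simple root does not change $\Ann L(\lambda)$. In particular,
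$\Ann L(\sigma\lambda)=\Ann L(\lambda)$ for mixed $\lambda$.
\end{itemize}
The conjugates of $\mu$ in $\mu+\Z^r$ form the set $\mathbf W'\mu$ if $\mu$ is not mixed. For mixed
$\mu$ they form $\mathbf W'\mu\sqcup\sigma\mathbf W'\mu$, and the two parts lie in different cosets of
the root lattice. So, for $x\in\Gamma$, the module $fL(x\mu)$ is $L(y\mu)$ or $L(\sigma y\mu)$ with
$y\in\Gamma$. Which case occurs depends only on $f$, since the weights of $X_f$ lie in one coset of
the root lattice.

In the first case, $x$ and $y$ lie in one right cell. In the second case, $\sigma\mu$ is dominant, so
$x$ and $\sigma y\sigma$ lie in one right cell; in particular, $\sigma$ preserves the two-sided cell of
$\Gamma$. Choose $\Omega$ by Lemma~\ref{cells}, $\sigma$-stable in the second case, and take
$x\in\Gamma\cap\Omega$. In both cases $y\in\Gamma\cap\Omega$. So $y=x$, and we put $\lambda=x\mu$.
\end{proof}

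\section{The multiplicity theorem}\label{s5}

\begin{proposition}\label{unique}
Let $\X$ be a simple $(U(\g),K)$-bimodule with $\X^\h\ne0$. Then $\dim\X^\h=1$. If $f\in F$ and
$(\X f)^\h\ne0$, then $\X f\simeq\X$.
\end{proposition}

\begin{proof}
Given $f$, choose $W_1=L(\lambda)$ by Proposition~\ref{fixed}. Let $0\ne\phi\in\X^\h$ and
$\Y=U(\g)\phi$. Then $\Y_K=\X$ and $\phi R\simeq R$. By Lemma~\ref{flat}(b), the map
$W_1\to\Y\otimes_RW_1$ given by $\phi$ has small kernel and hence is injective. Its image generates
the $\g$-module $\Y\otimes_RW_1$. So this module has a simple quotient $V_1$, and $V_1$ contains $W_1$.
We obtain embeddings $\Y\subset\cL(W_1,V_1)$ and $\X\subset\cL(W_1,V_1)_K$. By
Propositions~\ref{clifford}(a) and~\ref{singular}(b), the invariants of $\cL(W_1,V_1)_K$ are
one dimensional. This proves the first claim.

Assume that $(\X f)^\h\ne0$. If $fW_1\simeq W_1$, then $\X f$ is also a summand of $\cL(W_1,V_1)_K$ by
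Proposition~\ref{clifford}(b), so it must be isomorphic to $\X$. Otherwise
$W_2:=fW_1\simeq L(\sigma\lambda)$ and $X_f\subset\cL(W_2,W_1)$. Composition gives a non-zero map
$\Y\otimes_RX_f\to\cL(W_2,V_1)$ and hence an embedding $\X f\subset\cL(W_2,V_1)_K$. By
Proposition~\ref{clifford}(a), a non-zero $\phi'\in(\X f)^\h$ is a homomorphism $W_2\to V_1$.
Proposition~\ref{twovectors} shows that the bimodules $U(\g)\phi$ and $U(\g)\phi'$ are isomorphic.
Localizing, we get $\X\simeq\X f$.
\end{proof}

\begin{theorem}\label{upper}
Let $V$ be a simple $\g$-module and $W$ a simple $\h$-submodule with annihilator $I$. Then
$\dim\Hom_\h(W,V)$ is the degree of an irreducible projective representation of a subgroup of $S(W)$.
It equals $2^d$, where
$$
2d+1\le\max(k(I),1)\le\sqrt n.
$$
\end{theorem}

\begin{proof}
In Proposition~\ref{clifford}, choose $\X$ with $\X^\h\ne0$. Proposition~\ref{unique} gives
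$\dim\Hom_\h(W,V)=m$. The degree $m$ divides $|S'|$, and $m^2\le|S'|\le|A|$. Finally, a sum of $k$
distinct odd positive integers is at least $k^2$.
\end{proof}

Together with Proposition~\ref{singular}, this gives the following.

\begin{corollary}
A simple $\h$-module $W$ occurs at most once in the socle of any simple $\g$-module in each of the
following cases: $n\le8$; $k(\Ann W)\le2$; the map $U\to\cL(W,W)$ is surjective; $W$ is a highest
weight module.
\end{corollary}

\section{A construction of simple modules}\label{s6}

\begin{proposition}\label{realize}
Assume that $n\ge6$, that $R$ is simple, and that all Jordan blocks of $e$ have odd size, the largest
being at least $5$. Let $\cA\supset R$ be an algebra which is isomorphic to $\bigoplus_{f\in F}X_f$ as an
$R$-bimodule. Then there is an $\cA$-module which is simple over $R$.
\end{proposition}

\begin{proof}
The group $H$ acts on $\cA$ by automorphisms. We first find an $\cA$-module which is simple over $R$
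together with a finite group, and then turn that group into the monodromy of a connection.

{\it Step 1.} Let $N_0$ be a simple module over the finite dimensional algebra $\cA_\dagger$, and let
$A_0$ be its stabilizer in $A$. A finite central extension $\Pi$ of $A_0$ acts on $N_0$ compatibly with
$\cA_\dagger$. We claim that $N_0$ is simple over the semisimple algebra $R_\dagger\rtimes\Pi$. An
endomorphism of this module defines an $A$-invariant element, commuting with $R_\dagger$, in the quotient
$\bigoplus_{a\in A/A_0}\End_\C({}^aN_0)$ of $\cA_\dagger$. Such elements are homomorphisms of equivariant
bimodules from $R_\dagger$. Equivariant bimodules are semisimple and $R_\dagger$ occurs once in
$\cA_\dagger$. So the endomorphism is a scalar, as claimed.

The grading of $\h$ defined by $\mathfrak s$ is even. Let $\mathfrak m$ be its negative part,
$\eta=(e,\cdot)$, and $\mathfrak m_\eta=\{\xi-\eta(\xi)\mid\xi\in\mathfrak m\}$. By \cite{Gi} and
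\cite[Subsection~3.5]{Lo}, we have $\cA_\dagger=(\cA/\cA\mathfrak m_\eta)^{\ad\mathfrak m}$,
equivariantly. By Skryabin's theorem \cite{Sk}, taking vectors killed by $\mathfrak m_\eta$ is an
equivalence from $R$-modules with a locally nilpotent action of $\mathfrak m_\eta$ to
$R_\dagger$-modules. The same then holds for $\cA$, compatibly with restriction. Hence
$N=(\cA/\cA\mathfrak m_\eta)\otimes_{\cA_\dagger}N_0$ is an $\cA\rtimes\Pi$-module which is simple over
$R\rtimes\Pi$.

{\it Step 2.} We split off a Weyl algebra. The group $A$ centralizes the orthogonal Lie algebra of the
largest of the blocks chosen in Subsection~\ref{s2.3}. In this subalgebra, take a long root vector $z$ of
degree $-2$, normalized by $\eta(z)=1$, and its coroot $h_z$. The centralizer of $z$ and $h_z$ in $H$ is
the connected group $C=SL_2\times SO_{n-4}$, and it contains $A$. The $1$-eigenspace $\mathfrak v$ of
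$\ad h_z$ has dimension $2(n-4)$, and $\mathfrak v\oplus\C z$ is a Heisenberg algebra.

Since $[h_z,z]=2z$, Kashiwara's lemma shows that $\ker(z-1)$ is an equivalence from $\cA$-modules with a
locally nilpotent action of $z-1$ to modules over $(\cA/\cA(z-1))^{\ad z}$. The latter algebra contains
the Weyl algebra $\mathcal D=\mathcal D(\C^{n-4})$ generated by $\mathfrak v$, and $\ad\mathfrak v$ is
locally nilpotent on it. So it equals $\mathcal D\otimes\cA'$, where $\cA'$ is the centralizer of
$\mathcal D$. The same construction for $R$ gives $\mathcal D\otimes R'$ with $R'\subset\cA'$. Thus it
suffices to find a $\mathcal D\otimes\cA'$-module which is simple over $\mathcal D\otimes R'$.

The group $C$ acts on $\cA'$. Subtract from $\xi\in\mathfrak c=\operatorname{Lie}C$ the symmetric
quadratic element of $\mathcal D$ which has the same action on $\mathfrak v$. This gives an equivariant
linear map $j:\mathfrak c\to R'$ such that $\xi$ acts on $\cA'$ as $[j(\xi),\cdot\,]$.

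The bracket on $\mathfrak v$ pairs the even degrees $i$ and $-2-i$. Hence $\mathfrak v\cap\mathfrak m$
is Lagrangian, and it is $A$-stable. Let $N'\subset\ker(z-1)\subset N$ be the space of vectors on which
$\mathfrak v\cap\mathfrak m$ acts by $\eta$. By Kashiwara's lemma for $\mathcal D$, the
$\cA'\rtimes\Pi$-module $N'$ is simple over $R'\rtimes\Pi$.

{\it Step 3.} Choose a connected Galois \'etale cover $\tilde\Sigma\to\Sigma$ with group $\Pi$, where
$\Sigma$ is open in the affine line with coordinate $x$. Write $\bar p$ for the image of $p\in\Pi$ in $C$.
Since $C$ is connected, every $C$-torsor over $\C(x)$ is trivial \cite[Theorem~1.9]{St}. So, after
shrinking $\Sigma$, there is a morphism $c:\tilde\Sigma\to C$ with $c(py)=c(y)\bar p^{-1}$. On
$\mathcal O(\tilde\Sigma)\otimes N'$, viewed as a space of $N'$-valued functions, put
$$
(a\cdot s)(y)=\big(c(y)^{-1}a\big)s(y)\quad(a\in\cA'),\qquad
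\nabla s=\frac{ds}{dx}+j\Big(c^{-1}\frac{dc}{dx}\Big)s.
$$
The operator $\nabla$ commutes with this action of $\cA'$, and both commute with $\Pi$. Hence
$\mathcal M=(\mathcal O(\tilde\Sigma)\otimes N')^\Pi$ is a $\mathcal D(\Sigma)\otimes\cA'$-module.

We check that $\mathcal M$ is simple over $\mathcal D(\Sigma)\otimes R'$. The pullback of a submodule
to $\tilde\Sigma$ is a $\Pi$-stable subspace of $\mathcal O(\tilde\Sigma)\otimes N'$. Twisting by $c$ is
an automorphism of $\mathcal O(\tilde\Sigma)\otimes R'$, so the pullback is stable under the untwisted
action of this algebra. Being stable under $\nabla$, it is then stable under $d/dx$. Therefore it has
the form $\mathcal O(\tilde\Sigma)\otimes N''$ for an $R'\rtimes\Pi$-submodule $N''\subset N'$, and
simplicity follows.

Finally, embed $\Sigma$ into $\C^{n-4}$ as a closed curve. By Kashiwara's equivalence, the direct image
of $\mathcal M$ is a $\mathcal D\otimes\cA'$-module which is simple over $\mathcal D\otimes R'$.
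\end{proof}

\section{Sharpness of the bound}\label{s7}

\subsection{A family of highest weights}\label{s7.1}

Fix $d\ge1$ with $(2d+1)^2\le n$. Write $n=(2d+1)^2+2\ell$ if $n$ is odd, and $n=(2d+1)^2+1+2\ell$ if $n$
is even. Divide the $r$ coordinates into $\ell$ {\em free} coordinates and two {\em series} of blocks of
consecutive coordinates. A series has blocks numbered $1,\dots,p$.
\begin{itemize}
\item For odd $n$, both series have $p=d$, and block $j$ has size $2j$.
\item For even $n$, the series have $p=d$ and $p=d+1$, and block $j$ has size $2j-1$.
\end{itemize}
The blocks and the free coordinates define standard parabolic subalgebras $\mathfrak q\subset\h$ and
$\mathfrak q_\g\subset\g$ whose Levi factors are sums of general linear algebras. For odd $n$, the extra
coordinate of $\g$ is placed last and contributes $\mathfrak{gl}_1$. We write $\Delta(\nu)$ and
$\Delta_\g(\kappa)$ for the parabolic Verma modules, and $L_\g(\kappa)$ for the simple quotient of the
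latter, always with the shift by $\rho$.

Put $c=d+2$ for the first series and $c=d+\frac52$ for the second. In each series, let $b_i=c-i$ and
$a_i=b_i+\frac12$, so that $b_0>a_1>b_1>\dots>a_p>b_p>0$. Given a sign $\eps_j$ for each block of each
series, define weights $\nu_\eps$ of $\h$ and $\lambda_\eps$ of $\g$ as follows. For odd $n$, their entries
in block $j$ are, respectively,
$$
(a_1,\dots,a_j,-a_j,\dots,-a_1),\qquad
(b_0,b_1,\dots,b_{j-1},\eps_jb_j,-b_{j-1},\dots,-b_1).
$$
For even $n$, they are
$$
(a_1,\dots,a_{j-1},\eps_ja_j,-a_{j-1},\dots,-a_1),\qquad
(b_0,b_1,\dots,b_{j-1},-b_{j-1},\dots,-b_1).
$$
Choose $s_0,\dots,s_\ell$ such that $1,s_0,\dots,s_\ell$ are linearly independent over $\mathbb Q$. The
free coordinates of $\nu_\eps$ and $\lambda_\eps$ are $s_i$ and $s_i+\frac12$, for $1\le i\le\ell$. For odd
$n$, the extra coordinate of $\lambda_\eps$ is $s_0$ times the product of all the signs. For even $n$, we
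only allow those $\eps$ for which the blocks of $\nu_\eps$ contain an even number of negative entries in
total.

In both cases there are $4^d$ choices of $\eps$. All $\lambda_\eps$ have one central character $\chi$. All
$\nu_\eps$ are conjugate to the dominant weight $\mu$ obtained by sorting the absolute values in each
series. From now on, $I=\Ann L(\mu)$. This is the unique maximal ideal with its central character, so
$R$ is simple.

\begin{lemma}\label{orbit}
Every $L(\nu_\eps)$ has annihilator $I$. The Jordan type of $e$ is
$$
(4d+2\ell+1,\ 4d-1,\ 4d-3,\ \dots,\ 3,\ 1),
$$
with an additional part $1$ for even $n$. In particular, $|F|\le|A|=4^d$.
\end{lemma}

\begin{proof}
By \cite{BXX}, $\dim\mathfrak n-\Dim L(\mu)$ is a sum of one term for each series, computed as follows.
Take the Robinson-Schensted shape of the entries of the series followed by their negatives in reverse
order. Let $q_i$ be the number of boxes $(i,j)$ of this shape with $i+j\equiv n \pmod 2$. The term is
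$\sum_i(i-1)q_i$.

Our sequence is weakly decreasing, so the shape records the multiplicities of its entries. It is
$(2p,2p,2p-2,2p-2,\dots,2,2)$ for odd $n$ and $(2p-1,2p-1,\dots,3,3,1,1)$ for even $n$. The term equals
$\sum_{j=1}^p\binom{2j}2$ and $\sum_{j=1}^p\binom{2j-1}2$, respectively. Hence
$\Dim L(\mu)=\dim\h/\mathfrak q$ and $\Dim R=2\dim\h/\mathfrak q$.

We have $\Ann\Delta(\nu_\eps)\subset\Ann L(\nu_\eps)\subset I$. The associated variety of the first ideal
is the closure of the Richardson orbit of $\mathfrak q$, see \cite{BoB}, and has dimension
$2\dim\h/\mathfrak q$. So the two primitive ideals coincide and $e$ is a Richardson element. By
\cite[Theorem~7.3.3]{CM}, its Jordan type is found by adding $2$ to the first $b$ parts for each block of
size $b$, collapsing at each step. Taking the blocks in increasing order, we get
\begin{gather*}
(1),\ (3,1,1),\ (5,3,1),\ (7,5,3,1,1),\ \dots\quad\text{for odd }n,\\
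(1,1),\ (3,1),\ (5,3,1,1),\ (7,5,3,1),\ \dots\quad\text{for even }n.
\end{gather*}
Each free coordinate then adds $2$ to the first part.
\end{proof}

\begin{lemma}\label{count}
For odd $n$, the $4^d$ modules $L_\g(\lambda_\eps)$ are pairwise non-isomorphic, and
$L_\g(\lambda_\eps)_\mu\simeq L(\nu_\eps)$, which does not depend on $\eps$. For even $n$, the module
$L_\g(\lambda_\eps)$ does not depend on $\eps$, and $L_\g(\lambda_\eps)_\mu$ has the character of
$\bigoplus_{\eps'}\Delta(\nu_{\eps'})$.
\end{lemma}

\begin{proof}
The restriction of $\Delta_\g(\kappa)$ to $\h$ has an ascending filtration. Its subquotients are induced
from the tensor products of the inducing module with the symmetric powers of $\g/(\h+\mathfrak q_\g)$.
By the Pieri rule, it is filtered by the modules $\Delta(\nu)$, each taken once, where $\nu$
{\em interlaces} $\kappa$. This means that $\kappa_i-\nu_i\in\frac12+\Z$ for $i\le r$, and that
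$$
\kappa_i>\nu_i>\kappa_{i+1}>\dots>\kappa_{i'}>\nu_{i'}
$$
on each block $\{i,\dots,i'\}$, the free coordinates being counted as blocks of size one.

{\it Step 1.} The conjugates of $\mu$ in $\mu+\Z^r$ which decrease strictly on each block are the
$\nu_\eps$. Indeed, such a weight has the same free coordinates as $\mu$ and, in each series, the same
absolute values. The multiplicity of $a_1$ forces every block to contain $\pm a_1$ as often as it can.
This fills block $1$, and we continue with $a_2$, and so on.

Similarly, let $\kappa$ have central character $\chi$ and be interlaced by some $\nu_\eps$. Then $-b_0$
does not occur in its series, so each block of the series contains $b_0$. The same count for
$b_1,b_2,\dots$ shows that $\kappa$ is one of the $\lambda_\eps$. Conversely, every $\nu_{\eps'}$
interlaces every $\lambda_\eps$.

Hence, for central character $\chi$, we have $L_\g(\kappa)_\mu=0$ for every simple quotient of a
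$\Delta_\g(\kappa)$, unless $\kappa$ is one of the $\lambda_\eps$. This proves the lemma for even $n$. For
odd $n$, it shows that $\Delta(\nu_\eps)$ is simple and equals $\Delta_\g(\lambda_\eps)_\mu$. It remains
to check that $L_\g(\lambda_\eps)$ is not a composition factor of any $\Delta_\g(\kappa)$ with
$\kappa\ne\lambda_\eps$.

{\it Step 2.} Assume the contrary and choose $\kappa$ of minimal degree for the grading defined by
$\mathfrak q_\g$. By Jantzen's sum formula \cite{Ja1}, $L_\g(\lambda_\eps)$ occurs in some
$\Delta_\g(ws_\beta\kappa)$. Here $\beta$ is a root of the nilradical,
$\langle\kappa,\beta^\vee\rangle$ is a positive integer, and $w$ lies in the Weyl group of the Levi factor.
By minimality, $\lambda_\eps=ws_\beta\kappa$. So $\gamma=w\beta$ is a root of the nilradical,
$\langle\lambda_\eps,\gamma^\vee\rangle$ is a negative integer, and $s_\gamma\lambda_\eps$ has no repeated
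entry within a block.

By integrality, $\gamma$ involves two entries $x$ and $x'$ of one series. If they are in different blocks,
let $x$ be in the smaller one. If $s_\gamma$ swaps $x$ and $x'$, then a repetition appears, since $x$
already occurs in the larger block. Otherwise $s_\gamma$ replaces $x'$ by $-x$, and $x+x'<0$, so neither
entry is $b_0$. If both are in the same block, we may assume that $x$ is not the entry $\eps_jb_j$. In all
cases $-x$ occurs in the block of $x'$, in a position not changed by $s_\gamma$. So a repetition appears
again, a contradiction.
\end{proof}

\subsection{A bimodule fixed by $F$}\label{s7.2}

Since $R$ is simple, there are no non-zero small $(U,R)$-bimodules, and
$X_f\otimes_RX_{f'}\simeq X_{ff'}$. Consider the $(U(\g),R)$-bimodule
$$
\mathbb P=U(\g)/\big(U(\g)\ker\chi+U(\g)I\big).
$$
By Lemmata~\ref{orbit} and~\ref{count}, there is a simple module $W_0$ with annihilator $I$ which embeds
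into every $L_\g(\lambda_\eps)$. In particular, $\mathbb P\ne0$. By \eqref{centralizer}, $\mathbb P^H$ is
spanned by the generator $1$. So no proper subbimodule has non-zero invariants, and $\mathbb P$ has a
unique simple quotient $\Y$.

\begin{proposition}\label{stable}
We have $|F|=4^d$, and $\Y\otimes_RX_f\simeq\Y$ for all $f\in F$.
\end{proposition}

\begin{proof}
Let $F'$ be the stabilizer of $\Y$ in $F$. The functor $\Hom(X_f,-)=(-\otimes_RX_f)^H$ is exact on
$(U,R)$-bimodules, so each $X_f$ is projective. The left annihilator of a simple subquotient of the
bimodule $\Y_\mu$ is contained in $I$, and equals $I$ for reasons of dimension. Hence $\Y_\mu$ is a direct
sum of the $X_f$, with multiplicities $\dim(\Y\otimes_RX_f)^H$. If this number is non-zero, then
$\Y\otimes_RX_f$ is a simple quotient of $\mathbb P$. Thus $\Y_\mu\simeq\bigoplus_{f\in F'}X_f$, and
$(\Y\otimes_RW_0)_\mu$ has length $|F'|$.

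Let $V$ be one of the $L_\g(\lambda_\eps)$ and $\phi:W_0\to V$ an embedding. As $R$ is simple,
localization identifies the subbimodules of $\cL(W_0,V)$ with those of $\cL(W_0,V)_K$. By
Proposition~\ref{clifford}, the quotient $U(\g)\phi$ of $\mathbb P$ is semisimple, so it is $\Y$.
Therefore $\Y\otimes_RW_0$ maps onto each $V$, and hence onto the direct sum of the distinct ones.
Lemma~\ref{count} now gives $|F'|\ge4^d$, and Lemma~\ref{orbit} completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}\label{s7.3}

Theorem~\ref{upper} excludes all values which are not listed, and finite dimensional modules give the
values $0$ and $1$. It remains to obtain $2^d$ in the situation of Subsection~\ref{s7.1}.

The isomorphisms $\Y\otimes_RX_f\to\Y$ are unique up to scalars. They embed each $X_f$ into
$\End_\g(\Y)^{op}$, and the images form an $F$-graded algebra $\mathcal B=\bigoplus_{f\in F}X_f$. Since
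$F\simeq(\Z/2\Z)^{2d}$, there is a normalized $2$-cocycle $\psi$ whose twisted group algebra $\C^\psi[F]$
is the matrix algebra of size $2^d$. Let $\cA$ be $\mathcal B$ with the product
$b*b'=\psi(f,f')bb'$ for $b\in X_f$ and $b'\in X_{f'}$. By Lemma~\ref{orbit} and
Proposition~\ref{realize}, there is an $\cA$-module $W$ which is simple over $R$.

Define automorphisms $T_f$ of the $\g$-module $\Y\otimes_RW$ by
$$
T_f(yb\otimes w)=y\otimes b*w,\qquad y\in\Y,\ b\in X_f,\ w\in W.
$$
They satisfy $T_fT_{f'}=\psi(f,f')T_{ff'}$. The module $\Y\otimes_RW$ is non-zero, because $R$ is a direct
summand of $\Y$, and it is generated by $1\otimes W$. Let $V$ be a simple quotient. Then
$\Hom_\g(\Y\otimes_RW,V)$ is a non-zero module over $\C^\psi[F]$, so its dimension is at least $2^d$.
Restriction to $1\otimes W$ embeds it into $\Hom_\h(W,V)$. As $k(I)=2d+1$, Theorem~\ref{upper} gives
$\dim\Hom_\h(W,V)=2^d$. \qed

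\end{document}
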